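# Compressible non-resistive MHD near a constant magnetic field: critical data in $\mathbb R^2$ and global solutions in $\mathbb R^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study viscous compressible MHD without magnetic diffusion near a constant state with nonzero magnetic field. In $\mathbb R^2$ we prove global existence and uniqueness for all perturbations that are small in the critical space $B^1_{2,1}\times B^0_{2,1}$. No structural condition is imposed, and no low-frequency condition beyond $L^2$. In $\mathbb R^3$ we prove global existence, with a sharp decay rate, for small $H^3$ perturbations that are summable along the background field.

## 1. Introduction

Consider in $\mathbb R^d$, $d=2,3$, the system
$$
\begin{aligned}
&\rho_t+\operatorname{div}(\rho u)=0,\\
&\rho(u_t+u\cdot\nabla u)-\mathcal Lu+\nabla\big(P(\rho)+\tfrac12|B|^2\big)=B\cdot\nabla B,\\
&B_t+u\cdot\nabla B+B\operatorname{div}u=B\cdot\nabla u,\qquad \operatorname{div}B=0.
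\end{aligned}\tag{1.1}
$$
Here $\mathcal L=\mu\Delta+(\lambda+\mu)\nabla\operatorname{div}$ with $\mu>0$ and $\lambda+2\mu>0$. The pressure $P$ is smooth, with $\kappa:=P'(1)>0$. We write $w=(\rho-1,B-e_1)$ and always assume $\operatorname{div}B_0=0$.

### Known results

**The plane.** Hu [7] constructed global solutions in anisotropic Besov spaces of critical regularity. He assumes that there is a Jacobian matrix $A_0$, with $A_0-I$ small and decaying, such that
$$\det A_0=\rho_0,\qquad A_0B_0=\rho_0e_1.\tag{1.2}$$
This excludes, for example, a nonnegative compactly supported density bump in a uniform field. Wu and Wu [13] treated unconstrained data that are small in a high Sobolev norm and in an $L^1$-based norm. The best result known to us for unconstrained data is that of Zhu [15], who requires $(w_0,u_0)$ to be small in $H^3(\mathbb R^2)$. For the incompressible system, Ding, Pan and Zhu [6] require smallness in $H^2(\mathbb R^2)$.

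**Three dimensions.** Global solutions are known in a slab (Tan and Wang [12]). On $\mathbb T^3$ they are known for a Diophantine background field (Wu and Zhai [14]) and for symmetric data (Li, Li, Wu and Xu [9]). The incompressible problem in $\mathbb R^3$ was solved by Abidi and Zhang [1].

For (1.1) in $\mathbb R^3$, Hu remarks without proof that his theorem for constrained data extends, and an early preprint [16] announces small $H^2$ solutions. The recent literature nevertheless lists the small-data problem in $\mathbb R^3$ as open; see [11].

### New results

Let $\mathcal B^s=B^s_{2,1}(\mathbb R^2)$ be the inhomogeneous Besov space. The constants $\varepsilon_0$ and $C$ below depend only on $\mu,\lambda,P$.

**Theorem 1.** *Let $d=2$ and $\varepsilon:=\|w_0\|_{\mathcal B^1}+\|u_0\|_{\mathcal B^0}\le\varepsilon_0$. Then (1.1) has a unique global solution with $\rho>0$ and*
$$w\in C([0,\infty);\mathcal B^1),\qquad u\in C([0,\infty);\mathcal B^0)\cap L^1_{\rm loc}([0,\infty);\mathcal B^2).\tag{1.3}$$
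*It satisfies*
$$
\sup_{t\ge0}\big(\|w\|_{\mathcal B^1}+\|u\|_{\mathcal B^0}\big)+\|u\|_{L^1(0,1;\mathcal B^2)}+\|\nabla u\|_{L^2(1,\infty;\mathcal B^1)}+\|(w,u)\|_{L^4(1,\infty;L^\infty)}\le C\varepsilon.\tag{1.4}
$$

By Lemma 2.1 of [7], Hu's hypotheses make $w_0$ small in $\dot B^0_{2,1}\cap\dot B^1_{2,1}\subset\mathcal B^1$ and $u_0$ small in $\dot B^0_{2,1}\subset\mathcal B^0$. So Theorem 1 covers his data, and it removes both (1.2) and the anisotropic norms. It also covers Zhu's data, and more generally small data in $H^s\times H^{s-1}$ for every $s>1$. The regularity is that of Danchin's theorem [4] for the compressible Navier–Stokes equations.

In $\mathbb R^3$, let $S_n=(n,n+1)\times\mathbb R^2$, and for $\phi\in H^3$ set
$$\|\phi\|_{\mathcal X}=\sum_{n\in\mathbb Z}\|\phi\|_{H^3(S_n)}.$$
This norm is controlled by $\|\langle x_1\rangle^a\phi\|_{H^3}$ for any $a>1/2$, and also by $\|\phi\|_{W^{5,1}}$.

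For $w_0$ small in $\mathcal X$, take the integral curve of $B_0/\rho_0$ that is asymptotic to $(s,y')$ as $s\to-\infty$. As $s\to+\infty$ it is asymptotic to $(s,y')+Y_\infty(y')$; see Lemma 7. This defines the net displacement $Y_\infty$.

**Theorem 2.** *Let $d=3$ and $\varepsilon:=\|(w_0,u_0)\|_{\mathcal X}\le\varepsilon_0$. Then (1.1) has a unique global solution with $(w,u)\in C([0,\infty);H^3)$ and $u\in L^2_{\rm loc}([0,\infty);H^4)$. It satisfies*
$$
\|(w,u)(t)\|_{H^2}\le \frac{C\varepsilon}{(1+t)^{1/4}},\qquad
\|(w,u)(t)\|_{L^\infty}\le \frac{C\varepsilon}{(1+t)^{1/2}},\qquad
\int_0^t\|\nabla u\|_{L^\infty}\le C\varepsilon\log(2+t).
$$
*If $Y_\infty\not\equiv0$, the first rate is sharp: $\liminf_{t\to\infty}t^{1/4}\|\nabla w(t)\|_{L^2}>0$.*

For example, $Y_\infty\not\equiv0$ when $B_0=e_1$, $\rho_0\ge1$ and $\rho_0\not\equiv1$.

### Method and credit

In the plane we use the magnetic flux function as a coordinate. Every nonlinear term then contains a dissipated factor, so no bound on $\int_0^\infty\|\nabla u\|_{L^\infty}dt$ is needed.

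In space we use Lagrangian coordinates. The key step compares the displacement at time $t$ with the initial displacement averaged over a length $\sqrt{1+t}$ along field lines. This bounds the deformation gradient, and it also supplies the multiplier that yields decay. The div–curl lemma [3] controls the low frequencies.

Labels adapted to field lines come from [10, 1, 7]. The nonlinear total pressure is used as an unknown in [15, 9]. Writing a bad derivative of $u$ as a material derivative, which underlies our weight $\sigma$, appears in [15]. The cross term in Lemma 4 is of Kawashima type [8]. The uniqueness argument follows the Lagrangian approach of [5].

## 2. Preliminaries

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the $L^2$ norm and inner product. The symbol $O_k(\phi)$ denotes a smooth tensor-valued function of $\phi$, defined near $0$ and vanishing there to order $k$. Products of tensors denote contractions.

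### 2.1. Local theory

An *$H^3$ solution* is one with $(w,u)\in C([0,T];H^3)$ and $u\in L^2(0,T;H^4)$. We use the classical local theorem [8]: if $d\le3$, $(w_0,u_0)\in H^3$ and $\|w_0\|_\infty$ is small, there is a unique $H^3$ solution, whose lifespan is bounded below in terms of the $H^3$ norm of the data. Let $T^*$ be the maximal time of existence.

The system has the form
$$
w_t+u\cdot\nabla w=O_0(w)\nabla u,\qquad
u_t-\mathcal Lu=\mathcal F:=-u\cdot\nabla u+O_1(w)\nabla^2u+O_0(w)\nabla w.\tag{2.1}
$$

**Lemma 3.** *There is $\delta_0>0$ such that, if $T^*<\infty$ and $\|w\|_\infty\le\delta_0$ on $[0,T^*)$, then $\int_0^{T^*}\|u\|_{W^{1,\infty}}^2dt=\infty$.*

*Proof.* For $|\alpha|+|\beta|\le k$, Moser's inequality reads
$$\|\partial^\alpha\phi\,\partial^\beta\psi\|\lesssim\|\phi\|_\infty\|\psi\|_{H^k}+\|\psi\|_\infty\|\phi\|_{H^k}.$$
Put $n=\|(w,u)\|_{H^3}$. The $H^3$ energy estimate for (2.1) then gives
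$$
\tfrac{d}{dt}n^2+c\|\nabla u\|_{H^3}^2\le C\delta_0\|\nabla u\|_{H^3}^2+C(1+\|u\|_{W^{1,\infty}})\,n\,(n+\|\nabla u\|_{H^3}).
$$
If the integral were finite, the inequalities of Young and Gronwall would bound $n$, and the solution would extend past $T^*$. ∎

### 2.2. The linear structure

For $W=(r,b)\in\mathbb R\times\mathbb R^d$ and $U=(W,u)$, put
$$q=\kappa r+b_1,\qquad z=b-re_1,\qquad \mathsf e(U)=\tfrac12(\kappa r^2+|b|^2+|u|^2).\tag{2.2}$$
The map $W\mapsto(q,z)$ is a linear isomorphism, and $d\mathsf e=q\,dr+b\cdot dz+u\cdot du$. Hence solutions of
$$r_t+\operatorname{div}u=g,\qquad z_t=\partial_1u,\qquad u_t-\mathcal Lu+\nabla q-\partial_1b=f\tag{2.3}$$
satisfy
$$\partial_t\mathsf e(U)=u\cdot\mathcal Lu-\operatorname{div}(qu)+\partial_1(b\cdot u)+qg+u\cdot f.\tag{2.4}$$
Recall that $-\langle\mathcal Lu,u\rangle\ge c\|\nabla u\|^2$.

**Lemma 4.** *Assume the last equation of (2.3) and $\operatorname{div}b=\operatorname{div}h$. Let $\Phi=\nabla q-\partial_1b$. Then*
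$$
\tfrac d{dt}\langle u,\Phi\rangle+c\|(\nabla q,\partial_1W)\|^2\le C\big(\|\nabla u\|_{H^1}^2+\|(f,W_t,\partial_1h)\|^2\big).
$$

*Proof.* We have
$$\tfrac d{dt}\langle u,\Phi\rangle+\|\Phi\|^2=\langle\mathcal Lu+f,\Phi\rangle-\langle\operatorname{div}u,q_t\rangle+\langle\partial_1u,b_t\rangle.$$
Since $b-h$ is divergence free, $\|\nabla q\|^2+\|\partial_1(b-h)\|^2=\|\Phi+\partial_1h\|^2$. Also $\kappa\partial_1r=\partial_1q-\partial_1b_1$. Young's inequality finishes the proof. ∎

In both proofs, $q$ will be the exact total pressure
$$q=P(\rho)-P(1)+\tfrac12(|B|^2-1),\tag{2.5}$$
and $z$ will be an explicit function of $w$ with $z=B-\rho e_1+O_2(w)$. We then **define** $W$ by (2.2). Thus $W=w+O_2(w)$ is a smooth change of unknowns near $0$.

## 3. Proof of Theorem 1

### 3.1. Tools

Write $\phi^j=\Delta_j\phi$, $j\ge-1$, for the dyadic blocks, and set
$$\|\phi\|_{\mathcal B^s}=\sum_j2^{js}\|\phi^j\|,\qquad \|\phi\|_{\widetilde L^p\mathcal B^s}=\sum_j2^{js}\|\phi^j\|_{L^p_tL^2}\ \ge\ \|\phi\|_{L^p_t\mathcal B^s}.$$
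We use the following standard facts in $\mathbb R^2$ [2, Ch. 2].

- $\mathcal B^1\subset L^\infty$.
- Multiplication by an element of $\mathcal B^1$ is bounded on $\mathcal B^0$, $H^{1/2}$ and $\mathcal B^1$.
- $\|O_1(\phi)\|_{\mathcal B^1}\lesssim\|\phi\|_{\mathcal B^1}$ when $\|\phi\|_\infty$ is small.
- The Besov estimates also hold in the $\widetilde L^p$ norms, with Hölder's rule for the time exponents.

**Lemma 5.** $\ \sum_j2^j\|[v,\Delta_j]\phi\|\lesssim\|\nabla v\|_{\mathcal B^1}\|\phi\|_{\mathcal B^0}$.

*Proof.* For fixed $j$, split $v=v_{\rm lo}+v_{\rm hi}$ with $v_{\rm lo}=\sum_{k\le\max(j-4,-1)}v^k$. Spectral localization and the mean value theorem give
$$\|[v_{\rm lo},\Delta_j]\phi\|\lesssim2^{-j}\|\nabla v\|_\infty\sum_{|k-j|\le C}\|\phi^k\|.$$
By Bernstein's inequality, both $\|v_{\rm hi}\phi^j\|$ and $\|\Delta_j(v_{\rm hi}\phi)\|$ are $\lesssim2^j\|v_{\rm hi}\|\|\phi\|$. Finally, $\sum_j4^j\|v_{\rm hi}\|\lesssim\sum_{k\ge0}4^k\|v^k\|\lesssim\|\nabla v\|_{\mathcal B^1}$. ∎

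**Lemma 6.** *If $\Psi$ is a diffeomorphism of $\mathbb R^2$ with $\|\nabla\Psi-I\|_\infty\le\frac12$, then*
$$\|\phi\circ\Psi\|_{\mathcal B^1}\lesssim(1+\|\nabla\Psi-I\|_{\mathcal B^1})\|\phi\|_{\mathcal B^1}.$$

*Proof.* Composition is bounded on $L^2$ and $H^1$, hence on $H^{1/2}$. By the chain rule and the product law, it is bounded on $H^{3/2}$ with the stated constant. Now use $\mathcal B^1=(H^{1/2},H^{3/2})_{1/2,1}$. ∎

Until §3.5 we assume in addition that the data belong to $H^3$. No constant will depend on their $H^3$ norm.

### 3.2. The first unit of time

For $t\le1$ with $t<T^*$, let
$$m(t)=\|w\|_{\widetilde L^\infty\mathcal B^1}+\|u\|_{\widetilde L^\infty\mathcal B^0}+\|u\|_{L^1\mathcal B^2},$$
with time norms over $(0,t)$. From (2.1),
$$\|u^j(t)\|\lesssim e^{-c4^jt}\|u_0^j\|+\int_0^te^{-c4^j(t-s)}\|\mathcal F^j(s)\|\,ds.\tag{3.1}$$
This includes $j=-1$, because $t\le1$. While $m$ is small, the product laws give
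$$\|\mathcal F\|_{L^1\mathcal B^0}\lesssim m^2+\int_0^tm.$$
The $L^2$ estimate for $w^j$ and Lemma 5 give $\|w\|_{\widetilde L^\infty\mathcal B^1}\lesssim\varepsilon+\|u\|_{L^1\mathcal B^2}$. Hence $m\lesssim\varepsilon+m^2+\int_0^tm$. By Gronwall's inequality and continuity, $m\lesssim\varepsilon$.

Using $\sqrt t\le\sqrt{t-s}+\sqrt s$ in (3.1), we also get
$$
\|\sqrt t\,u\|_{\widetilde L^2\mathcal B^2}\lesssim\varepsilon+\|\mathcal F\|_{L^1\mathcal B^0}+\|\sqrt t\,\mathcal F\|_{\widetilde L^2\mathcal B^0}\lesssim\varepsilon+\varepsilon\|\sqrt t\,u\|_{\widetilde L^2\mathcal B^2}.
$$
The last term is absorbed. Lemma 3 now shows that $T^*>1$, and
$$m(1)+\|\sqrt t\,u\|_{L^2(0,1;\mathcal B^2)}\lesssim\varepsilon.\tag{3.2}$$
Fix $t_0\in[\frac12,1]$ with $\|(w,u)(t_0)\|_{\mathcal B^1}\lesssim\varepsilon$.

### 3.3. Flux coordinates

We work on an interval $[t_0,T]$ on which $\|w\|_\infty$ is small. Choose $\psi$ with $\nabla_x\psi=(-B_2,B_1)$. The induction equation says that $\nabla_x(\psi_t+u\cdot\nabla_x\psi)=0$. After adding a function of time, we may assume $\psi_t+u\cdot\nabla_x\psi=0$.

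The map $x\mapsto y=(x_1,\psi(t,x))$ is a diffeomorphism. From now on, unmarked derivatives and norms refer to $y$. With $D_t$ the material derivative,
$$
\partial_{x_1}=\partial_1-B_2\partial_2,\qquad \partial_{x_2}=B_1\partial_2,\qquad B\cdot\nabla_x=B_1\partial_1,\qquad D_t=\partial_t+u_1\partial_1.
$$

The Jacobian matrices of this map and its inverse are $I+O_1(w)$. Lemma 6 therefore gives
$$\|w\|_{\mathcal B^1_y}\lesssim(1+\|w\|_{\mathcal B^1_y})\|w\|_{\mathcal B^1_x},$$
and the same with $x$ and $y$ exchanged. Both norms are finite, so if one is small then so is the other. In that case Lemma 6 shows that the $\mathcal B^1_x$ and $\mathcal B^1_y$ norms of any function are uniformly equivalent.

Take $q$ as in (2.5), and
$$z=\big(\log(B_1/\rho),\ B_2/B_1\big).$$
We have $D_t\rho=-\rho\operatorname{div}_xu$ and $D_tB=B_1\partial_1u-B\operatorname{div}_xu$. So (1.1) becomes
$$D_tr+\operatorname{div}u=g,\qquad D_tz=\partial_1u+ke_2,\qquad D_tu-\mathcal Lu+\nabla q-\partial_1b=f,\tag{3.3}$$
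where
$$
g=O_1(W)\nabla u,\qquad k=-b_2\partial_1u_1,\qquad f=O_1(W)(\nabla^2u,\nabla q,\partial_1W)+O_0(W)\nabla W\nabla u.
$$
Since $b_2=z_2$, the constraint $\operatorname{div}_xB=0$ reads $\partial_2b_2=\partial_1(1/B_1)$. Consequently
$$\nabla b_2=O_0(W)\partial_1W,\qquad \operatorname{div}b=\operatorname{div}h,\qquad h:=(b_1+B_1^{-1}-1)e_1=O_2(W).\tag{3.4}$$
Finally, the weight $\sigma=\rho/B_1=e^{-z_1}$ satisfies $\sigma_t+\partial_1(\sigma u_1)=0$. Hence
$$\frac d{dt}\int\sigma\phi\,dy=\int\sigma D_t\phi\,dy.\tag{3.5}$$

### 3.4. The global estimate

With time norms over $[t_0,T]$, define
$$
\mathcal E_j=2^j\|U^j\|_{L^\infty L^2},\qquad \mathcal D_j=2^j\|\nabla u^j\|_{L^2L^2}+\|(\nabla q,\nabla b_2,\partial_1U)^j\|_{L^2L^2}.
$$
Let $M_j=\mathcal E_j+\mathcal D_j$ and $M=\sum_jM_j$. For an $H^3$ solution, $M$ is finite and continuous in $T$. At $T=t_0$ we have $M\lesssim\varepsilon$. We claim that, while $M$ is small,
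$$M\lesssim\varepsilon+M^{3/2}.\tag{3.6}$$

Let $\mathcal R_j=[u_1,\Delta_j]\partial_1U$ and
$$
\mathcal N_j=\|(f,\partial_1h,u_1\partial_1U)^j\|_{L^2L^2}+2^j\|(g,k)^j\|_{L^2L^2}+2^j\|\mathcal R_j\|_{L^1L^2}.
$$
The quantity $M$ controls $U$ in $\widetilde L^\infty\mathcal B^1$, $\nabla u$ in $\widetilde L^2\mathcal B^1$, and $(\nabla q,\partial_1U)$ in $\widetilde L^2\mathcal B^0$. The product laws and Lemma 5 thus give
$$\sum_j\mathcal N_j\lesssim M^2.\tag{3.7}$$

**Low frequencies.** Let $\Pi(\rho)=\rho\int_1^\rho(P(s)-P(1))s^{-2}ds$, which is comparable to $(\rho-1)^2$. The physical energy identity is
$$\frac d{dt}\int\Big(\tfrac12\rho|u|^2+\Pi(\rho)+\tfrac12|B-e_1|^2\Big)dx=\int u\cdot\mathcal L_xu\,dx.$$
The change of coordinates is uniformly bi-Lipschitz, so
$$\|U\|_{L^\infty L^2}+\|\nabla u\|_{L^2L^2}\lesssim\varepsilon.\tag{3.8}$$

**High frequencies.** For $j\ge0$, Bernstein's inequality gives
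$$2^j\|(q^j,b_2^j)\|_{L^2L^2}+4^j\|u^j\|_{L^2L^2}+2^j\|u^j\|_{L^2L^\infty}\lesssim\mathcal D_j.\tag{3.9}$$
Apply $\Delta_j$ to (3.3) and use $D_tU^j=(D_tU)^j+\mathcal R_j$. As in (2.4),
$$
D_t\mathsf e(U^j)=u^j\cdot\mathcal Lu^j-\operatorname{div}(q^ju^j)+\partial_1(b^j\cdot u^j)+q^jg^j+b_2^jk^j+u^j\cdot f^j+d\mathsf e(U^j)\mathcal R_j.
$$
Multiply by $4^j\sigma$ and integrate in space and time, using (3.5) on the left. We estimate the right side with (3.9).

In the first two terms, write $\sigma=1+(\sigma-1)$. The constant part gives the viscous dissipation. The rest is at most $CM\mathcal D_j^2$.

After an integration by parts, the third term is at most
$$4^j\|\partial_1\sigma\|_{L^2L^2}\|b^j\|_{L^\infty L^2}\|u^j\|_{L^2L^\infty}\lesssim M\mathcal E_j\mathcal D_j.$$

The last four terms are at most $CM_j\mathcal N_j$. Altogether,
$$\mathcal E_j^2+4^j\|\nabla u^j\|_{L^2L^2}^2\lesssim4^j\|U^j(t_0)\|^2+M_j(MM_j+\mathcal N_j).$$
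Take square roots and sum over $j\ge0$, using Cauchy–Schwarz and (3.7). Adding (3.8) gives
$$\|U\|_{\widetilde L^\infty\mathcal B^1}+\|\nabla u\|_{\widetilde L^2\mathcal B^1}\lesssim\varepsilon+M^{3/2}.\tag{3.10}$$

**The remaining dissipation.** Apply Lemma 4 to $U^j$ for each $j\ge-1$, treating $u_1\partial_1U$ as a source. This gives
$$\|(\nabla q,\partial_1W)^j\|_{L^2L^2}\lesssim\mathcal E_j+2^j\|\nabla u^j\|_{L^2L^2}+\mathcal N_j.$$
By (3.4), $\|\nabla b_2\|_{\widetilde L^2\mathcal B^0}\lesssim\|\partial_1W\|_{\widetilde L^2\mathcal B^0}$. Together with (3.7) and (3.10), this proves (3.6).

By continuity, $M\lesssim\varepsilon$ and $\|w\|_\infty\lesssim\varepsilon$ up to $T^*$. By §3.3 and $\nabla_xu=O_0(W)\nabla u$, the bounds for $(w,u)$ in $L^\infty\mathcal B^1$ and for $\nabla_xu$ in $L^2\mathcal B^1$ also hold in the $x$ variables. Lemma 3 gives $T^*=\infty$.

Bernstein's inequality in $y_2$ and Agmon's inequality in $y_1$ give $\|U^j\|_\infty^2\lesssim2^j\|U^j\|\|\partial_1U^j\|$. Hence $\|U\|_\infty^2\lesssim\|U\|_{\mathcal B^1}\|\partial_1U\|_{\mathcal B^0}$, which yields the $L^4L^\infty$ bound. This proves (1.4) for $H^3$ data.

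### 3.5. General data and uniqueness

**Existence.** Approximate the data by $\sum_{j\le n}\Delta_j(w_0,u_0)$, which preserves $\operatorname{div}B_0=0$. The corresponding solutions satisfy (1.4) and (3.2) uniformly in $n$. On bounded time intervals they are bounded in $L^2\mathcal B^1$. By (2.1), their time derivatives are bounded in $L^2H^{-2}$.

By the Aubin–Lions lemma, a subsequence converges strongly in $L^2_{\rm loc}$ of space-time. Since $w$ is uniformly bounded, we can pass to the limit in the conservative form of (1.1). The bounds persist by the Fatou property.

We have $u_t\in L^1_{\rm loc}\mathcal B^0$, so $u\in C\mathcal B^0$. The function $w$ solves a transport equation whose velocity gradient and source lie in $L^1_{\rm loc}\mathcal B^1$. Hence $w\in C\mathcal B^1$ [2, Thm. 3.19].

**Uniqueness.** Suppose that a second solution in the class (1.3) agrees with ours at a time $t_1\ge0$. Write each solution in its own Lagrangian coordinates, starting from the identity at $t_1$.

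Let $v$ be the velocity in these coordinates and $F=I+\int_{t_1}^t\nabla v$. Then $\rho=\rho(t_1)/\det F$ and $B=FB(t_1)/\det F$. The momentum equation becomes
$$\rho(t_1)v_t=\operatorname{div}\big(\mathbb A(F)\nabla v+\Sigma(y,F)\big),\qquad \Sigma=(B\otimes B-qI)\operatorname{cof}F.$$
Here $\mathbb A$ is smooth and $\operatorname{div}(\mathbb A(I)\nabla v)=\mathcal Lv$. Near $F=I$, the function $\Sigma$ is Lipschitz in $F$, uniformly in $y$.

Let $(v',F')$ belong to the second solution. On a short time interval both $F$ and $F'$ are close to $I$. Also $v'-v\in L^2H^1$ and $\rho(t_1)(v'-v)_t\in L^2H^{-1}$. We may therefore test the difference of the equations with $v'-v$, keeping the coercive term $\mathbb A(F')\nabla(v'-v)$ on the left. For $J(t)=\int_{t_1}^t\|\nabla(v'-v)\|^2$ we obtain
$$
J(t)\lesssim\int_{t_1}^t(1+\|\nabla v\|_\infty^2)\|F'-F\|^2ds\le\int_{t_1}^t(s-t_1)(1+\|\nabla v\|_\infty^2)J(s)\,ds.
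$$
The coefficient is integrable by (3.2) and (1.4), so $J=0$. The solutions thus agree slightly beyond $t_1$, and by continuity they agree for all time. ∎

## 4. Proof of Theorem 2

### 4.1. Labels adapted to the field lines

Write $y=(y_1,y')$. Let $\zeta=B_0/\rho_0-e_1$, so that $\|\zeta\|_{\mathcal X}\lesssim\varepsilon$.

**Lemma 7.** *There is a $C^1$ diffeomorphism $X_0=\mathrm{id}+Y_0$, with $Y_0$ bounded, such that*
$$Y_0(y)=\int_{-\infty}^{y_1}\zeta(X_0(s,y'))\,ds,\qquad (\rho_0\circ X_0)\det\nabla X_0=1.$$
*Moreover $\|\phi\circ X_0\|_{\mathcal X}\lesssim\|\phi\|_{\mathcal X}$, the same holds in $H^3$, and*
$$\sup_{y_1}\|\partial^\alpha Y_0(y_1,\cdot)\|_{L^2(\mathbb R^2)}\lesssim\varepsilon\qquad(|\alpha|\le3).\tag{4.1}$$

*Proof.* By Sobolev embedding, $\sum_n\|\zeta\|_{W^{1,\infty}(S_n)}\lesssim\varepsilon$. So the integral equation is a contraction on the unit ball of $C_b(\mathbb R^3)$.

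Suppose first that $\zeta\in C_c^\infty$. Then $Y_0$ is smooth, has bounded support in $y'$, and is independent of $y_1$ near $y_1=\pm\infty$. Differentiating the equation gives $\|\nabla Y_0\|_\infty\lesssim\varepsilon$, so $X_0$ is a diffeomorphism.

Let $\Lambda<\infty$ be the sum over $\alpha$ of the left sides of (4.1). The chain rule and the embedding $H^1(S_n)\subset L^4(S_n)$ give
$$\|\phi\circ X_0\|_{H^3(S_n)}\lesssim(1+\Lambda)\sum_{|m-n|\le1}\|\phi\|_{H^3(S_m)}.\tag{4.2}$$
Hence $\Lambda\lesssim\|\zeta\circ X_0\|_{\mathcal X}\lesssim(1+\Lambda)\varepsilon$, and so $\Lambda\lesssim\varepsilon$.

For general $\zeta$, approximate in $\mathcal X$ by test functions. The fixed points converge uniformly, and the bounds persist. In particular $Y_0\in H^3_{\rm loc}\subset C^1$, and (4.2) holds.

Since $\partial_1X_0=(B_0/\rho_0)\circ X_0$, Liouville's formula gives
$$\partial_1\big[(\rho_0\circ X_0)\det\nabla X_0\big]=\big((\operatorname{div}B_0)\circ X_0\big)\det\nabla X_0=0.$$
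The bracket tends to $1$ as $y_1\to-\infty$. ∎

Take the local $H^3$ solution and solve $X_t=u(t,X)$ with $X(0)=X_0$. From now on all functions are composed with $X$. Put
$$Y=X-y,\qquad G=\nabla Y,\qquad F=I+G,\qquad \mathcal C=\operatorname{cof}F.$$
The quantity $\rho\det F$ is conserved. The vectors $B/\rho$ and $\partial_1X$ solve the same linear ODE in $t$, with the same initial value. Therefore
$$\rho\det F=1,\qquad B=\rho Fe_1.\tag{4.3}$$

Take $q$ as in (2.5), and
$$z=B/\rho-e_1=\partial_1Y.$$
Lemma 7 gives $\|U_0\|_{\mathcal X}\lesssim\varepsilon$. On compact subintervals of $[0,T^*)$, standard flow estimates give $Y-Y_0,\,U\in L^\infty H^3$ and $U_t\in L^\infty H^1$. This justifies the computations below.

### 4.2. The bootstrap norm and the deformation gradient

Define
$$\|\phi\|_*=\sup_{y_1}\big(\|\phi(y_1,\cdot)\|_{L^2\cap L^\infty(\mathbb R^2)}+\|\nabla\phi(y_1,\cdot)\|_{L^4(\mathbb R^2)}\big),$$
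where $\nabla$ is the full gradient. Then
$$
\|\phi\|_*^2\lesssim\|\phi\|_{H^2}\|\partial_1\phi\|_{H^1},\qquad
\|\phi\psi\|_{H^1}+\|\psi\nabla\phi\|\lesssim\|\phi\|_*\|\psi\|_{H^1}.\tag{4.4}
$$
For the first inequality, start from
$$\|\phi(y_1,\cdot)\|^2_{H^{s+1/2}}\le2\|\phi\|_{L^2_{y_1}H^{s+1}_{y'}}\|\partial_1\phi\|_{L^2_{y_1}H^s_{y'}}.$$
Apply it to $\phi$ with $s=1$ and to $\nabla\phi$ with $s=0$. Then use $H^{3/2}(\mathbb R^2)\subset L^\infty$ and $H^{1/2}(\mathbb R^2)\subset L^4$. The second inequality follows from Hölder's inequality on each slice.

Write $\tau=1+t$; inside a time integral, $\tau$ refers to the integration variable. Set
$$\mathcal D_s[U]=\|\nabla u\|_{H^s}+\|(\nabla q,\partial_1U)\|_{H^{s-1}},\qquad \mathcal D=\mathcal D_2[U],\qquad \mathcal D'=\mathcal D_1[\partial_1U].$$
For $T<T^*$, define
$$
M(T)^2=\sup_{t\le T}\ \tau^{-1/2}\Big\{\tau\|U\|_{H^2}^2+\tau^2\|\partial_1U\|_{H^1}^2+\int_0^t(\tau\mathcal D^2+\tau^2\mathcal D'^2)\Big\}.\tag{4.5}
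$$
This function is continuous, and $M(0)\lesssim\varepsilon$. Let $\eta=\varepsilon+M(T)$. We will prove that, while $\eta$ is small,
$$\eta\lesssim\varepsilon+\eta^2.\tag{4.6}$$

Put $\Theta=\tau^{-1/2}\|U\|_{H^2}+\mathcal D+\tau^{1/2}\mathcal D'$. For $t\le T$, (4.4) and (4.5) give
$$
\begin{gathered}
\|U\|_{H^2}\le\eta\tau^{-1/4},\qquad \|\partial_1U\|_{H^1}\le\eta\tau^{-3/4},\qquad \|U\|_*\lesssim\eta\tau^{-1/2},\\
\|\nabla u\|_*\lesssim\tau^{-1/4}\Theta,\qquad \int_0^t\tau\Theta^2\lesssim\eta^2\tau^{1/2}.
\end{gathered}\tag{4.7}
$$
By Cauchy–Schwarz, the integral of $\Theta$ over $\{2^n\le\tau\le2^{n+1},\ t\le T\}$ is $\lesssim\eta2^{n/4}$. Since $G_t=\nabla u$, it follows that
$$\|G-G_0\|_{H^2}\le\int_0^t\Theta\lesssim\eta\tau^{1/4},\qquad \int_0^t\|\nabla u\|_\infty\lesssim\eta\log(2+t).\tag{4.8}$$

For $R\ge1$, define
$$A_R\phi=\frac1R\int_0^R\phi(y-se_1)\,ds,\qquad I_R\phi=\int_0^R\Big(1-\frac sR\Big)\phi(y-se_1)\,ds.$$
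Then $\phi-A_R\phi=\partial_1I_R\phi$. Young's inequality in $y_1$ gives
$$\|A_R\phi\|_{H^3}\lesssim R^{-1/2}\|\phi\|_{\mathcal X},\qquad \|I_R\phi\|_{H^3}\lesssim R^{1/2}\|\phi\|_{\mathcal X}.\tag{4.9}$$

Given $t\le T$, take $R=(1+t)^{1/2}$ and define the comparison function
$$V(s)=Y(s)-A_RY_0=I_Rz_0+\int_0^su,\qquad 0\le s\le t.\tag{4.10}$$
By (4.8) and (4.9),
$$\partial_1V=z-A_Rz_0,\qquad \sup_{s\le t}\|\nabla V(s)\|_{H^2}\lesssim\eta R^{1/2}.\tag{4.11}$$

**Lemma 8.** *For all $t\le T$, we have $\|G(t)\|_*+\|Y(t)\|_{\rm BMO}\lesssim\eta$.*

*Proof.* By (4.7), (4.9) and (4.11), $\|\partial_1\nabla V(t)\|_{H^1}\lesssim\eta R^{-1/2}$. In (4.4) the powers of $R$ cancel, so $\|\nabla V(t)\|_*\lesssim\eta$. By (4.1), $\|A_RG_0\|_*\le\|G_0\|_*\lesssim\varepsilon$. Since $G(t)=\nabla V(t)+A_RG_0$, the first bound follows.

For an axis-parallel cube $Q$ of side $\ell$, Poincaré's inequality gives
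$$\frac1{|Q|}\int_Q|Y-Y_Q|^2\lesssim\frac1\ell\int_Q|G|^2\le\sup_{y_1}\|G(y_1,\cdot)\|_{L^2(\mathbb R^2)}^2\lesssim\eta^2.$$
This is the second bound. ∎

### 4.3. The nonlinear terms

By (4.3), $\nabla_x=\rho\,\mathcal C\nabla$ and $B\cdot\nabla_x=\rho\partial_1$. The rows of $\mathcal C$ are divergence free. With $\mathbb S=\mu\nabla_xu+(\lambda+\mu)(\operatorname{div}_xu)I$, the equations become
$$\rho_t=-\rho^2\,\mathcal C:\nabla u,\qquad z_t=\partial_1u,\qquad u_t=\operatorname{div}(\mathbb S\,\mathcal C)-\mathcal C\nabla q+\partial_1B.$$
Also $\mathcal C^\top B=e_1$, so $\mathcal C^\top(B-e_1)$ is divergence free. Since $W=w+O_2(w)$, we find that $U$ solves (2.3) and that $\operatorname{div}b=\operatorname{div}h$, with
$$
\begin{aligned}
f&=\operatorname{div}(O_1(G)\nabla u)-(\mathcal C-I)\nabla q+\partial_1O_2(W),\\
g&=-(\mathcal C-I):\nabla u+O_0(G)\,W\,\nabla u,\\
h&=b-\mathcal C^\top(B-e_1)=O_1(G)W.
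\end{aligned}\tag{4.12}
$$
Here we used $W=O_1(G)$, which follows from (4.3). For the same reason, $g=O_1(G)\nabla u$ and $O_2(W)=O_1(G)W$.

Define
$$\mathcal N_s[f,g,h]=\|(f,g)\|_{\dot H^{-1}}+\|g\|_{H^s}+\|(f,\partial_1h)\|_{H^{s-1}}.$$
Set $\mathcal N=\mathcal N_2[f,g,h]$ and $\mathcal N'=\mathcal N_1[\partial_1f,\partial_1g,\partial_1h]$.

**Lemma 9.** $\ \mathcal N+\tau^{1/2}\mathcal N'\lesssim\eta\,\Theta$.

*Proof.* **Norms of nonnegative order.** Let $K=O_1(G)$. Then $\|K\|_*\lesssim\eta$ and $\partial_1K=O_0(G)\nabla z$. By (4.4) and (4.7),
$$
\|\partial_1K\|_{H^1}\lesssim\|U\|_{H^2},\qquad
\|\psi\,\partial_1K\|\lesssim\eta\tau^{-1/2}\|\psi\|_{H^1},\qquad
\|\partial_1^2K\|\lesssim\|\partial_1\nabla z\|+\|z\|_*\|z\|_{H^2}\lesssim\Theta.
$$
Moreover,
$$|\nabla^2K|\lesssim|\nabla^2(G-G_0)|+\big(|\nabla^2G_0|+|\nabla G|^2\big).$$
By (4.8), the first term is $O(\eta\tau^{1/4})$ in $L^2$. By (4.1) and Lemma 8, the bracket is $O(\eta)$ in $L^\infty_{y_1}L^2_{y'}$; we pair it with $\|\nabla u\|_{L^2_{y_1}L^\infty_{y'}}\lesssim\mathcal D$. The Leibniz rule now gives
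$$
\begin{aligned}
\|K\nabla u\|_{H^2}&\lesssim\eta\mathcal D+\eta\tau^{1/4}\|\nabla u\|_\infty\lesssim\eta\Theta,\\
\|K\nabla q\|_{H^1}&\lesssim\eta\mathcal D,\\
\|\partial_1(KW)\|_{H^1}&\lesssim\eta\mathcal D+\|\partial_1K\|_{H^1}\|W\|_*\lesssim\eta\Theta.
\end{aligned}
$$
With one more $\partial_1$, it gives
$$
\begin{aligned}
\|\partial_1(K\nabla u)\|_{H^1}&\lesssim\eta\mathcal D'+\|\partial_1K\|_{H^1}\|\nabla u\|_*,\\
\|\partial_1(K\nabla q)\|&\lesssim\eta\mathcal D'+\eta\tau^{-1/2}\|\nabla q\|_{H^1},\\
\|\partial_1^2(KW)\|&\lesssim\eta\mathcal D'+\eta\tau^{-1/2}\|\partial_1W\|_{H^1}+\|\partial_1^2K\|\|W\|_\infty.
\end{aligned}
$$
Each of the last three right sides is $\lesssim\eta\tau^{-1/2}\Theta$.

These six bounds control all norms of nonnegative order in $\mathcal N$ and $\mathcal N'$. They also control the $\dot H^{-1}$ norms of $\operatorname{div}(K\nabla u)$ and of its $\partial_1$ derivative.

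**The cofactor terms in $\dot H^{-1}$.** Let $\phi$ be $q$ or a component of $u$. For $(i,k,l)$ cyclic, $(\mathcal C\nabla\phi)_i=\det(\nabla X_k,\nabla X_l,\nabla\phi)$. Hence
$$((\mathcal C-I)\nabla\phi)_i=\nabla Y_k\cdot(\nabla X_l\times\nabla\phi)+\nabla Y_l\cdot(\nabla\phi\times e_k).$$
Each term has the form $\nabla Y_m\cdot E$, with $\operatorname{div}E=0$ and $\|E\|\lesssim\|\nabla\phi\|$.

The div–curl lemma [3] states that $E\cdot\nabla\chi$ lies in the Hardy space $\mathcal H^1$, with norm $\lesssim\|E\|\|\nabla\chi\|$. At each time $Y$ is bounded. So for $\chi\in C_c^\infty$, duality between $\mathcal H^1$ and BMO gives
$$\Big|\int\chi\,\nabla Y_m\cdot E\Big|=\Big|\int Y_m\,E\cdot\nabla\chi\Big|\lesssim\|Y\|_{\rm BMO}\|E\|\|\nabla\chi\|.$$
By Lemma 8, and the same argument for $\partial_1\phi$,
$$\|(\mathcal C-I)\nabla\phi\|_{\dot H^{-1}}\lesssim\eta\mathcal D,\qquad \|(\mathcal C-I)\nabla\partial_1\phi\|_{\dot H^{-1}}\lesssim\eta\mathcal D'.$$
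The components of $(\partial_1\mathcal C)\nabla\phi$ are sums of terms $\nabla z_m\cdot E=\operatorname{div}(z_mE)$, again with $\operatorname{div}E=0$ and $\|E\|\lesssim\|\nabla\phi\|$. Thus
$$\|(\partial_1\mathcal C)\nabla\phi\|_{\dot H^{-1}}\lesssim\|z\|_\infty\mathcal D\lesssim\eta\tau^{-1/2}\mathcal D.$$

**The other terms in $\dot H^{-1}$.** They have the form $Z\xi$, with $Z=O_0(G)W$ and $\xi\in\{\partial_1W,\nabla u\}$. We have $\|\xi\|\le\mathcal D$ and $\|\partial_1\xi\|\le\mathcal D'$. Also
$$\|Z\|_{L^3}\lesssim\eta,\qquad \|\partial_1Z\|_{L^3}\lesssim\|\partial_1W\|_{H^1}+\|W\|_\infty\|z\|_{H^2}\lesssim\eta\tau^{-3/4}.$$
Hölder's inequality and the embedding $L^{6/5}(\mathbb R^3)\subset\dot H^{-1}$ finish the proof. ∎

### 4.4. Weighted energy estimates

Splitting frequencies at $1$ gives
$$
\begin{aligned}
|\langle\phi,\psi\rangle_{H^s}|&\lesssim(\|\phi\|_{\dot H^{-1}}+\|\phi\|_{H^{s-1}})\|\nabla\psi\|_{H^s},\\
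|\langle\phi,\psi\rangle_{H^s}|&\lesssim(\|\phi\|_{\dot H^{-1}}+\|\phi\|_{H^{s}})\|\nabla\psi\|_{H^{s-1}}.
\end{aligned}\tag{4.13}
$$
For a small fixed $\delta>0$, let
$$\mathcal E_s[U]=\int\mathsf e(\langle D\rangle^sU)\,dy+\delta\langle u,\Phi\rangle_{H^{s-1}}\approx\|U\|_{H^s}^2.$$
Apply (2.4) to $\langle D\rangle^sU$ and Lemma 4 to $\langle D\rangle^{s-1}U$. By (4.13), $|\langle f,u\rangle_{H^s}|+|\langle g,q\rangle_{H^s}|\lesssim\mathcal N_s\mathcal D_s$. Therefore
$$\tfrac d{dt}\mathcal E_s+c\mathcal D_s^2\le C\mathcal N_s^2.$$

We use this for $U$ with $s=2$, and for $\partial_1U$ with $s=1$. Since $\mathcal E_1[\partial_1U]\lesssim\mathcal D^2$, we get
$$
\begin{aligned}
\tfrac d{dt}(\tau\mathcal E_2[U])+c\tau\mathcal D^2&\le C\|U\|_{H^2}^2+C\tau\mathcal N^2,\\
\tfrac d{dt}(\tau^2\mathcal E_1[\partial_1U])+c\tau^2\mathcal D'^2&\le C\tau\mathcal D^2+C\tau^2\mathcal N'^2.
\end{aligned}
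$$
Add a small multiple of the second inequality to the first, and integrate. By Lemma 9 and (4.7),
$$M(T)^2\lesssim\varepsilon^2+\eta^4+\sup_{t\le T}\tau^{-1/2}\int_0^t\|U\|_{H^2}^2.\tag{4.14}$$

### 4.5. The space-time estimate

**Lemma 10.** *Let $\beta=\varepsilon+\eta^2$, $t\le T$ and $R=(1+t)^{1/2}$. Then $\int_0^t\|U\|_{H^2}^2\lesssim\eta\beta R$.*

*Proof.* By (4.8) and Lemma 9,
$$\int_0^t\mathcal D\lesssim\eta R^{1/2},\qquad \int_0^t\mathcal N\lesssim\eta^2R^{1/2}.\tag{4.15}$$

**The velocity.** Write $U=U^\flat+U^\sharp$, where $U^\flat$ solves (2.3) with $f=g=0$ and data $A_RU_0$. By (2.4) and (4.9), $\|U^\flat(s)\|_{H^2}\lesssim\varepsilon R^{-1/2}$ for all $s$.

The remainder $U^\sharp$ solves (2.3) with sources $f,g$ and data $\partial_1I_RU_0$. Let
$$\mathsf E=\int\mathsf e\big(|D|^{-1}\langle D\rangle^2U^\sharp\big)\,dy.$$
Then $\mathsf E(0)^{1/2}\lesssim\|I_RU_0\|_{H^2}\lesssim\varepsilon R^{1/2}$. The identity (2.4), which does not require the divergence constraint, gives
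$$\tfrac d{ds}\mathsf E+c\|u^\sharp\|_{H^2}^2\le C\mathcal N\,\mathsf E^{1/2}.$$
By (4.15), $\|u^\sharp\|_{L^2(0,t;H^2)}\lesssim\beta R^{1/2}$. Since $t^{1/2}\le R$, we conclude that
$$\|u\|_{L^2(0,t;H^2)}\lesssim\beta R^{1/2},\qquad \|V(t)\|_{H^2}\lesssim\beta R^{3/2},\tag{4.16}$$
where $V$ is defined by (4.10).

**The density and the field.** Let $p(s)=\operatorname{div}I_Rb_0+\int_0^sg$. The first equation of (2.3) and $z_0=b_0-r_0e_1$ give
$$\operatorname{div}V=-r+A_Rr_0+p.$$
By (4.9) and (4.15), $\|p\|_{\dot H^{-1}}+\|p\|_{H^2}\lesssim\beta R^{1/2}$.

Test the last equation of (2.3) with $V$ in $H^2$. We use $\partial_sV=u$, $\partial_1V=z-A_Rz_0$, and the identity $qr+b\cdot z=\kappa r^2+|b|^2$. With all inner products in $H^2$, the result is
$$
\begin{aligned}
&\frac d{ds}\Big(\langle u,V\rangle-\tfrac12\langle\mathcal LV,V\rangle\Big)+\kappa\|r\|_{H^2}^2+\|b\|_{H^2}^2\\
&\qquad=\|u\|_{H^2}^2+\langle f,V\rangle+\langle q,p\rangle+\langle q,A_Rr_0\rangle+\langle b,A_Rz_0\rangle.
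\end{aligned}
$$
Integrate over $(0,t)$. The contributions are bounded as follows.

- The velocity term is $\lesssim\beta^2R$, by (4.16).
- The term $\langle f,V\rangle$ contributes $\lesssim\eta^3R$, by (4.11), (4.13) and (4.15).
- The term $\langle q,p\rangle$ contributes $\lesssim\beta R^{1/2}\int_0^t\mathcal D\lesssim\eta\beta R$, by (4.13).
- The last two terms contribute $\lesssim\varepsilon R^{-1/2}\int_0^t\|U\|_{H^2}\lesssim\varepsilon\eta R$.
- The boundary term at $s=0$ is $O(\varepsilon^2R)$, by (4.9).
- At $s=t$ we have $-\langle\mathcal LV,V\rangle\ge0$ and $|\langle u,V\rangle|\lesssim\eta R^{-1/2}\cdot\beta R^{3/2}$.

Since $\beta\lesssim\eta$, each bound is $\lesssim\eta\beta R$. ∎

### 4.6. Global existence and decay

Lemma 10 and (4.14) give $\eta^2\lesssim\eta(\varepsilon+\eta^2)$, which is (4.6). By continuity, $\eta\lesssim\varepsilon$ for all $T<T^*$.

By Lemma 8, $X(t)$ is uniformly bi-Lipschitz and $\nabla_x=O_0(G)\nabla$. So (4.4) gives $\|(w,u)\|_{H^2_x}\lesssim\|U\|_{H^2_y}$. The three upper bounds in Theorem 2 now follow from (4.7) and (4.8).

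Moreover, $\|w\|_\infty\lesssim\varepsilon$ and $\|u\|_{W^{1,\infty}_x}\lesssim\varepsilon+\Theta$. The latter is square integrable on bounded time intervals. Lemma 3 gives $T^*=\infty$. Uniqueness is part of the local theory.

### 4.7. Sharpness

We have $Y_\infty=\int_{\mathbb R}z_0\,dy_1\in H^3(\mathbb R^2)$. If $Y_\infty\not\equiv0$, then $m:=\|\nabla Y_\infty\|_{L^2(\mathbb R^2)}>0$. In $L^2(\mathbb R^2)$, the slice $G_0(y_1,\cdot)$ tends to $0$ as $y_1\to-\infty$, and to $\nabla Y_\infty$ as $y_1\to+\infty$. Define
$$\delta_L\phi=\frac1L\int_0^L\big(\phi(s,\cdot)-\phi(s-L,\cdot)\big)\,ds.$$
Then $\|\delta_LG_0\|_{L^2(\mathbb R^2)}\to m$ as $L\to\infty$.

Take $L=N\tau^{1/2}$. By (4.8),
$$\|\delta_L(G-G_0)\|_{L^2(\mathbb R^2)}\le2L^{-1/2}\|G-G_0\|\le C\varepsilon N^{-1/2}.$$
Fix $N$ so large that the right side is at most $m/4$. Then, for large $t$,
$$\frac m2\le\|\delta_LG\|_{L^2(\mathbb R^2)}\le L^{1/2}\|\partial_1G\|=N^{1/2}\tau^{1/4}\|\nabla z\|\lesssim N^{1/2}\tau^{1/4}\|\nabla_xw\|_{L^2_x}.$$
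This proves the lower bound and completes the proof of Theorem 2. ∎
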